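\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\hE}{\widehat E}
\newcommand{\hP}{\widehat P}
\newcommand{\cA}{\mathcal A}

\title[The logarithmic delay in random environments]{The logarithmic delay of Fisher--KPP fronts in random environments: low disorder in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
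Bramson (1978) and G\"artner (1982) located Fisher--KPP fronts in a homogeneous medium up to a bounded error: the front trails its linear motion by an explicit multiple of $\log t$. This law survives in periodic media and fails in one-dimensional i.i.d.\ media. Whether it can hold in an i.i.d.\ medium of higher dimension has remained open. We prove that it holds on $\Z^d$ for every $d\ge4$ when the disorder is low. For finitely supported initial data, the front reaches a distant site, in any direction, within a tight error of a deterministic time with G\"artner's coefficient $(d+2)/2$. For a planar front normal to a coordinate axis we obtain Bramson's coefficient $3/2$. The same expansions hold for branching random walk in a spatial random environment. The proof uses an auxiliary ballistic walk and its regeneration structure, following work of Bazaes, Mukherjee, Ram\'irez and Saglietti on large deviations. The main estimate is an exponential bound on the intersections of two such walks which remains valid under a barrier and an endpoint constraint.
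\end{abstract}

\maketitle

\section{Introduction and background}

Consider the Fisher--KPP equation on $\Z^d$ with i.i.d.\ positive reaction rates $\xi(x)$,
\begin{equation}\label{kpp}
\partial_tu(t,x)=\Delta u(t,x)+\xi(x)f(u(t,x)),\qquad u(0,\cdot)=u_0,
\end{equation}
where $\Delta u(x)=\sum_{|e|=1}(u(x+e)-u(x))$ and the standard example is $f(u)=u(1-u)$. The state $1$ invades the state $0$, and the basic problem is to find the time at which the invasion reaches a distant site. In homogeneous and periodic media this time is the sum of a linear term, a logarithmic term and a bounded remainder \cite{B83,G82,HNRR16,Sh19}. For static i.i.d.\ media in dimension $d\ge2$, the linear term is the subject of homogenization and shape theorems \cite{LS05,CP07}. To our knowledge the next term has not been identified for any non-degenerate medium of this kind. Theorem \ref{thm} identifies it, with a tight remainder, for $d\ge4$ and low disorder.

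The answer differs from those known in other random media. In $d=1$ the environment produces Gaussian fluctuations of order $\sqrt t$ in the position of the front \cite{CD20} (see also \cite{N11}), so no deterministic centering is accurate to logarithmic order. In an environment which is random in time, the coefficient of the logarithm itself changes \cite{MM19}. In our setting the disorder changes the speed, but the centering is deterministic and the coefficients $(d+2)/2$ and $3/2$ are those of the homogeneous equation.

We take the method from \cite{BMRS23}. There a random walk in a random environment is compared with a ballistic walk in a deterministic one. The environment becomes a random weight on the paths of this auxiliary walk, and second moments are controlled by the intersections of two copies. To see a logarithmic term, we must carry out this comparison on events of polynomially small probability and lose only a constant factor. This is the main technical step, and Section \ref{sec:outline} describes it.

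Equation \eqref{kpp} has a probabilistic counterpart. Let $X$ be the continuous-time walk with generator $\Delta$, with law $P_x$ when started from $x$. In \emph{branching random walk in random environment} (BRWRE), particles move as independent copies of $X$, and a particle at $y$ splits in two at rate $\xi(y)$. We write $P^\xi_x$ for the quenched law started from one particle at $x$, and $\mathbf P$ for the joint law of the environment and the particles. If $f(u)=u(1-u)$ and $u_0=\mathbf 1_B$, McKean's representation \cite{M75} reads
\begin{equation}\label{mckean}
u(t,x)=P^\xi_x(\text{some particle is in $B$ at time $t$}).
\end{equation}

\section{Main result}

We work under the following two assumptions.

\smallskip\noindent\textbf{Assumption A.} Under $\P$, the variables $(\xi(x))_{x\in\Z^d}$ are i.i.d.\ and bounded, with mean $\beta>0$.

\smallskip\noindent\textbf{Assumption B.} $f\in C^2[0,1]$, $f(0)=f(1)=0$, $f'(0)=1$, and $0<f(u)\le u$ for $0<u<1$.

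\smallskip
We measure the disorder by $\mathrm{dis}(\P):=\|\xi(0)-\beta\|_{L^\infty(\P)}$. The constants in our result come from the averaged exponent
\begin{equation}\label{Lambda}
\Lambda(\theta):=\limsup_{t\to\infty}\frac1t\log\E E_0\exp\Big(\langle\theta,X_t\rangle+\int_0^t\xi(X_s)\,\dd s\Big),\qquad\theta\in\R^d .
\end{equation}
At low disorder, Lemma \ref{lem:tilt} shows that for each unit vector $e$ the infimum
\begin{equation}\label{speed}
c_*(e):=\inf_{\langle\theta,e\rangle>0}\frac{\Lambda(\theta)}{\langle\theta,e\rangle}
\end{equation}
is attained at a unique point, which we call $\theta_e$.

\begin{theorem}\label{thm}
For every $d\ge4$ and $\beta>0$ there is $\eps=\eps(d,\beta)>0$ with the following property. Let Assumptions A and B hold with $\mathrm{dis}(\P)\le\eps$, and let $u$ be the $[0,1]$-valued solution of \eqref{kpp} in one of these two cases.
\begin{enumerate}
\item[(i)] The datum $u_0:\Z^d\to[0,1]$ is finitely supported and not identically zero. For $x\ne0$ and $e=x/|x|$, set
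\[
t_x:=\frac{|x|}{c_*(e)}+\frac{d+2}{2\Lambda(\theta_e)}\log|x| .
\]
\item[(ii)] The datum is $u_0(x)=\mathbf 1\{\langle x,e_1\rangle\le0\}$. For $x$ with $n=\langle x,e_1\rangle\ge1$, set
\[
t_x:=\frac{n}{c_*(e_1)}+\frac{3}{2\Lambda(\theta_{e_1})}\log n .
\]
\end{enumerate}
Then for every $\eta>0$ there is $L<\infty$ such that, for all these $x$,
\[
\P\Big(u(t,x)\le\eta\ \text{ for all }0\le t\le t_x-L,\quad u(t,x)\ge1-\eta\ \text{ for all }t\ge t_x+L\Big)\ge1-\eta .
\]
\end{theorem}

\begin{cor}\label{cor}
Let $d$ and $\P$ be as in Theorem \ref{thm}, and start the BRWRE at the origin. Let $\mathcal T_x$ be the first time a particle visits $x$, and let $\mathcal M_t$ be the largest first coordinate of a particle at time $t$. With $t_x$ as in case (i), the families
\[
\big(\mathcal T_x-t_x\big)_{x\neq0}\qquad\text{and}\qquad\Big(\mathcal M_t-c_*(e_1)t+\frac{3}{2\langle\theta_{e_1},e_1\rangle}\log t\Big)_{t\ge1}
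\]
are tight under $\mathbf P$.
\end{cor}

\begin{remark}[Scope]
The disorder is small but fixed, and $\eps$ does not depend on the direction, on $f$ or on $u_0$. The remainder is bounded in probability, uniformly in $x$. We do not claim an almost sure bound for all $x$ at once, or convergence to a travelling wave. The hypothesis $d\ge4$ is used only for the square summability in \eqref{gsum}. For $d=2,3$, quenched and averaged Lyapunov exponents of closely related polymer models differ at arbitrarily low disorder \cite{Z13}. We therefore expect the theorem to fail there, but we do not prove this.
\end{remark}

\begin{remark}[Literature on the logarithmic delay]
The coefficient $3/2$ is due to Bramson \cite{B78,B83} and the coefficient $(d+2)/2$ to G\"artner \cite{G82}. Periodic media were treated by Hamel, Nolen, Roquejoffre and Ryzhik \cite{HNRR16} and, in higher dimensions, by Shabani \cite{Sh19}. For homogeneous lattice equations see \cite{BFRZ23} and the recent work of Hu \cite{H26} on $\Z^d$, and for periodic lattice equations see \cite{HW26}. For homogeneous branching random walk, see \cite{AR09} for the maximum and \cite{BZ24} for first passage times. In a one-dimensional spatial random environment, the maximum is tight around its quenched median \cite{CDa26}, which is a random centering.
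\end{remark}

\begin{remark}[Previous results at low disorder]
In $d\ge4$, regeneration and second moments give equality of quenched and averaged exponential rates. This was shown for random potentials by Flury \cite{Fl08} and Zygouras \cite{Z09}, and for random walks in random environments by Yilmaz \cite{Y11} and in \cite{BMRS23}. Ioffe and Velenik \cite{IV12} also obtained convergence of the normalized partition function and diffusivity. In our setting such results concern the linearization of \eqref{kpp}, that is, the expected number of particles. That expectation does not locate the nonlinear front: already in a homogeneous medium it predicts the coefficients $d/2$ and $1/2$.
\end{remark}

\subsection{Outline of the proof}\label{sec:outline}\

\noindent\textbf{Step 1.} For a prescribed velocity we introduce a ballistic walk with constant jump rates, and cut paths at its regeneration times. The averaged Feynman--Kac weight factorizes over the pieces. After normalization by $\Lambda$, the pieces are the steps of a random walk on $\Z^d\times\R$. All bounds on this walk are uniform in the law of the environment. This step follows \cite[Section 3]{BMRS23}.

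\smallskip\noindent\textbf{Step 2.} We count particles which stay behind a barrier. A first moment with a curved barrier shows that the front is not early. A second moment with a straight barrier shows that it is not late. This scheme goes back to \cite{B78}, and we use ideas from the versions in \cite{AS10,R13}. Here the moments are also averaged over the environment.

\smallskip\noindent\textbf{Step 3.} Averaging makes two paths attract each other at their common sites. We expand this attraction over matchings between their regeneration pieces. We then show that forcing a path through $k$ given sites multiplies the barrier probability by at most $C^k$ times a product of kernels. For $d\ge4$ the kernel is square summable, so the expansion converges at low disorder. The same expansion decorrelates translated copies of the particle count, which raises a positive probability to one close to $1$.

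\subsection{Organization of the article}
Section \ref{sec:aux} contains Step 1 and states the two estimates we need, Propositions \ref{prop:one} and \ref{prop:two}. Section \ref{sec:main} deduces the main results from them. The two propositions are proved in Section \ref{sec:tech}.

\section{An auxiliary ballistic walk and its barrier estimates}\label{sec:aux}

Throughout, $\mathrm{dis}(\P)\le\eps\le\beta/4$. In Sections \ref{sec:aux} and \ref{sec:tech}, the constants $c,C>0$ depend only on $d$ and $\beta$ unless otherwise indicated. In particular they depend neither on $\P$ nor on $\eps$.

\subsection{The auxiliary walk}
Let $\Lambda_0(\theta):=\beta+2\sum_i(\cosh\langle\theta,e_i\rangle-1)$. The function $\Lambda$ is convex and invariant under the symmetries of the lattice, and $|\Lambda-\Lambda_0|\le\eps$. Let
\[
I(v):=\sup_\theta\,[\langle\theta,v\rangle-\Lambda(\theta)].
\]
Suppose that $|I(v)|\le\beta/4$. Comparison with $\Lambda_0$ gives $|v|\le C$, and shows that any maximizer satisfies $\langle\theta,v\rangle\ge\beta/2+|\theta|^2$. So all maximizers lie in an annulus $\{r_0\le|\theta|\le r_1\}$, where $r_0,r_1>0$ depend only on $d$ and $\beta$. Up to a lattice symmetry, every point of this annulus belongs to
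\[
\Theta:=\big\{\theta:\ |\theta|<2r_1,\ \langle\theta,e_1\rangle>r_0/(2\sqrt d)\big\}.
\]

For $\theta\in\Theta$, let $Q$ be the law of the walk from $0$ which jumps by $e$ at rate $\e^{\langle\theta,e\rangle}$. Up to time $t$, its density with respect to $P_0$ is $\exp(\langle\theta,X_t\rangle+\beta t-\Lambda_0(\theta)t)$. We call $\ell(y):=\langle y,e_1\rangle$ the \emph{level} of $y$ and write $T_l$ for the hitting time of level $l$. Under $Q$ the level has drift at least $c$.

A finite path $\gamma$ has a duration $\tau(\gamma)$, a displacement $Y(\gamma)$ and a size
\[
D(\gamma):=\tau(\gamma)+\#\{\text{jumps of }\gamma\}.
\]
Its \emph{sites} are those at which it spends positive time. A \emph{cut time} of $\gamma$ is the hitting time of a level above the starting level, provided that $\gamma$ does not go below that level afterwards. We use three kinds of \emph{pieces}:
\begin{itemize}
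\item a \emph{head} is a path whose final time is its one and only cut time;
\item a \emph{block} is a head which never goes below its starting level;
\item a \emph{tail} is a path with no cut time.
\end{itemize}
Cut a path at all its cut times. If it is stopped on first hitting a level above its start, the result is a head followed by blocks. A general path is either a tail, or a head followed by blocks and a tail. Distinct pieces of one path occupy disjoint sets of levels.

On paths stopped at hitting times, $P(\dd\gamma)$ denotes the law of $X_{[0,T_l]}$, summed over $l$. On tails and general paths, it denotes the law of $X_{[0,s]}$, integrated over $s\ge0$. We use the same convention for $Q$. By the strong Markov property, these measures factorize over the pieces.

Let $\mathfrak r$ be the first time $T_l$, $l\ge1$, after which the infinite path never goes below level $l$.

\begin{lemma}\label{lem:Q}
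There is $\delta=\delta(d,\beta)>0$ such that $E^Q\exp(4\delta D(X_{[0,\mathfrak r]}))\le C$ for all $\theta\in\Theta$. The $Q$-measure of the set of blocks is $1$, and the $Q$-integral of $\e^{3\delta D}$ over each kind of piece is at most $C$.
\end{lemma}

\begin{proof}
This is the usual regeneration argument \cite{SZ99}. Let $B$ be the hitting time of level $-1$. Then $q_0:=Q(B=\infty)=1-\e^{-2\langle\theta,e_1\rangle}\ge c$. On $\{B<\infty\}$, let $S$ be the first time after $B$ at which a new maximal level is reached. By Chernoff's bound,
\[
Q(B<\infty,\,S>t)\le Q(t/2<B<\infty)+Q\Big(\ell(X_t)\le\max_{s\le t/2}\ell(X_s)\Big)\le C\e^{-ct}.
\]
Hence $E^Q[\e^{cS};B<\infty]\le1-q_0/2$ for a smaller $c$. Start this trial at $T_1$, which has exponential tails, and repeat it until $B=\infty$. This gives an exponential moment for $\mathfrak r$. The jump rate is bounded, so the first claim follows.

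The law of $X_{[0,\mathfrak r]}$ is $q_0$ times the restriction of $Q(\dd\gamma)$ to heads. This head is a block exactly when $B=\infty$, so blocks have mass $1$. Finally, if $X_{[0,s]}$ is a tail then $s<\mathfrak r$.
\end{proof}

From now on we also assume $\eps\le\delta/4$.

\subsection{A renewal structure for the averaged weights}
Define
\[
A(\gamma):=\E\exp\int_0^{\tau(\gamma)}\xi(\gamma_s)\,\dd s,\qquad V(\gamma):=\Lambda(\theta)\tau(\gamma)-\langle\theta,Y(\gamma)\rangle,
\]
and
\begin{equation}\label{Qdef}
\Q(\dd\gamma):=\e^{-V(\gamma)}A(\gamma)\,P(\dd\gamma).
\end{equation}
The environment is i.i.d.\ and distinct pieces share no site, so $\Q$ also factorizes over the pieces. Its density with respect to $Q$ lies between $\e^{-2\eps\tau}$ and $\e^{2\eps\tau}$. Therefore
\begin{equation}\label{expmom}
\int\e^{2\delta D}\,\dd\Q\le C\qquad\text{over heads, over blocks and over tails.}
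\end{equation}

\begin{lemma}\label{lem:ren}
For $\theta\in\Theta$, the restriction $\hP$ of $\Q$ to blocks is a probability measure. Under $\hP$, the pair $(Y,\tau)$ has a density on $\Z^d\times\R$ which is at most $C\e^{-c(|y|+t)}$ everywhere, and at least $c$ on
\begin{equation}\label{minor}
\{e_1,\,2e_1,\,e_1+e_2,\dots,e_1+e_d\}\times[1,2].
\end{equation}
On $\Theta$ the function $\Lambda$ is analytic, its Hessian is positive definite, and $\nabla\Lambda=\hE Y/\hE\tau$.
\end{lemma}

\begin{proof}
Let $F(\theta,r):=\int_{\rm blocks}\e^{\langle\theta,Y\rangle-r\tau}A\,\dd P$. By Lemma \ref{lem:Q}, $F$ is analytic near $\{\theta\in\Theta,\ |r-\Lambda_0(\theta)|\le\eps\}$, with $\partial_rF<0$ and $F(\theta,\Lambda_0+\eps)\le1\le F(\theta,\Lambda_0-\eps)$. So the equation $F=1$ has a unique solution $r(\theta)$, which is analytic.

Let $Z(t)$ be the expectation in \eqref{Lambda}. With $r(\theta)$ in place of $\Lambda(\theta)$ in \eqref{Qdef}, the durations of the blocks form a renewal process. Heads have finite mass, and tails of duration $s$ have mass at most $\e^{2\eps s}Q(\mathfrak r>s)\le C$. Decomposing a path into pieces gives $\e^{-r(\theta)t}Z(t)\le C(1+t)$. Conversely, keep only the paths made of blocks up to a time in $[t-1,t]$, with no jump afterwards. The renewal theorem gives $\liminf_t\e^{-r(\theta)t}Z(t)>0$. Thus $r=\Lambda$ on $\Theta$, and $\hP$ is a probability measure.

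A block with $(Y,\tau)=(y,t)$ is a tail ending at $y-e_1$, followed by one jump. Its density is therefore at most $C\e^{2\eps t}Q(\mathfrak r>t,X_t=y-e_1)$, and Lemma \ref{lem:Q} gives the upper bound. For the lower bound, use the blocks with successive jumps $(e_1)$, $(e_1,-e_1,e_1,e_1)$ and $(e_j,e_1)$, $j\ge2$. Differentiating $F(\theta,\Lambda(\theta))=1$ gives the gradient, and shows that the Hessian is $\mathrm{Cov}(Y-\tau\nabla\Lambda)/\hE\tau$. This is positive definite by \eqref{minor}.
\end{proof}

\begin{lemma}\label{lem:tilt}
On $\{|I|<\beta/4\}$ the function $I$ is analytic, and the supremum defining $I(v)$ is attained at a unique point $\theta(v)=\nabla I(v)$, at which $\nabla\Lambda=v$. For each unit vector $e$ we have $I(c_*(e)e)=0$, and $\theta_e:=\theta(c_*(e)e)$ is the unique minimizer in \eqref{speed}.
\end{lemma}

\begin{proof}
The maximizers form a convex subset of the annulus. By Lemma \ref{lem:ren} and symmetry, $\Lambda$ is analytic with positive definite Hessian near the annulus. This gives uniqueness, and the inverse function theorem gives analyticity. The convex function $I$ is finite, negative at $0$ and tends to infinity. So there is a unique $s>0$ with $I(se)=0$. Then $\Lambda(\theta)\ge s\langle\theta,e\rangle$ for all $\theta$, with equality only at $\theta(se)$. Since $\Lambda>0$, we get $s=c_*(e)$.
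\end{proof}

\subsection{The two main estimates}
Fix $\theta\in\Theta$ and set
\[
\mu:=\frac{\hE Y}{\hE\ell(Y)},\qquad\kappa:=\frac{\hE V}{\hE\ell(Y)},\qquad H(\gamma):=V(\gamma)-\kappa\,\ell(Y(\gamma)).
\]
We call $H$ the \emph{height}, and write $H(s)$ for its value on the part of a path up to time $s$. It is additive along paths and centered under $\hP$. We have $|\mu|+|\kappa|\le C$ and $\sup_s|H(s)|\le CD(\gamma)$.

Let $h(z):=1+z$ and $\alpha:=(d-1)/2$. For $y\in\Z^d$ with $l=\ell(y)$, define
\[
g(y):=(1+|l|)^{-\alpha}\Big(1+\frac{|y-l\mu|}{\sqrt{1+|l|}}\Big)^{-d}.
\]
Directly from the definition,
\begin{equation}\label{gmod}
g(y)\le C(1+|y'|)^{2d}\,g(y+y'),\qquad\sum_{\ell(y)=l}g(y)\le C .
\end{equation}
Since $d\ge4$ means $\alpha>1$, it follows that
\begin{equation}\label{gsum}
\sum_{\ell(y)=l}g(y)^2\le C(1+|l|)^{-\alpha},\qquad\sum_{y\in\Z^d}g(y)^2\le C .
\end{equation}
The last series converges uniformly in $\theta$. By the Cauchy--Schwarz inequality,
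\[
\chi(\rho):=\sup_{\theta\in\Theta}\sum_yg(y)g(y+\rho e_2)\longrightarrow0\qquad\text{as }|\rho|\to\infty,\ \rho\in\Z .
\]

A \emph{target} at level $n\ge1$ is a set $\Gamma$ of one of two kinds. A \emph{point target} is a single site of level $n$, and then we put $a:=(d+2)/2=3/2+\alpha$. A \emph{planar target} is the whole level $n$, and then $a:=3/2$.

Let $K$ be the constant of Proposition \ref{prop:one}(c) below. For $\ell(y)<n$ and $z\ge0$, let $\cA(y,z,\Gamma)$ be the set of paths from $y$, stopped at $T_n$, which end in $\Gamma$ and satisfy
\[
z+H(s)\ge0\quad\text{for all }s\le T_n,\qquad z+H(T_n)\in[K,K+1].
\]
Let $\cA^+(\Gamma)$ be the set of paths in $\cA(0,K,\Gamma)$ which never go below level $0$.

\begin{prop}\label{prop:one}
Let $\theta\in\Theta$, $z,j\ge0$, $y\in\Z^d$ and $l=\ell(y)$.
\begin{enumerate}
\item[(a)] Let $l\ge1$, and let $\varphi:\Z^d\to[-z,\infty)$ satisfy $|\varphi(x)-\varphi(x')|\le(d+1)\log(1+|x-x'|)$. Consider the paths from $0$, stopped at $T_l$, which end at $y$, satisfy $H(s)\ge\varphi(\gamma_s)$ at all cut times, and have $H-\varphi(y)\in[j,j+1]$. Their $\Q$-measure is at most $Ch(z)^2h(j)^2\,l^{-3/2}g(y)$.
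\item[(b)] Let $l\ge0$. Consider the general paths from $0$ to $y$ with $z+H(s)\ge0$ for all $s$ and $z+H\in[j,j+1]$. The $\Q$-integral of $\e^{\delta D(\mathrm{tail})}$ over these paths is at most $Ch(z)h(j)(1+l)^{-3/2}g(y)$.
\item[(c)] One can choose $K=K(d,\beta)$ so that $\Q(\cA^+(\Gamma))\ge cn^{-a}$ whenever $n\ge C$ and $\Gamma$ is planar or equal to $\{n\mu\}\subset\Z^d$.
\end{enumerate}
\end{prop}

For two paths $\gamma,\gamma'$ with local times $L_x,L'_x$, let $J:=\sum_x\min(L_x,L'_x)$. For $s'\le s$ we have
\[
\E\e^{(s+s')\xi(0)}\le\e^{(\beta+\eps)s'}\,\E\e^{s\xi(0)}\le\e^{2\eps s'}\,\E\e^{s\xi(0)}\,\E\e^{s'\xi(0)}.
\]
Taking the product over sites gives the analogue of the comparison used in \cite[Section 5.2]{BMRS23}:
\begin{equation}\label{inter}
\E\exp\sum_x(L_x+L'_x)\xi(x)\le A(\gamma)A(\gamma')\,\e^{2\eps J}.
\end{equation}
We write $D_0$ and $D_0'$ for the sizes of the heads of $\gamma$ and $\gamma'$.

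\begin{prop}\label{prop:two}
If $\eps=\eps(d,\beta)$ is small enough, the following holds for every $\theta\in\Theta$ and every target $\Gamma$ at level $n$.
\begin{enumerate}
\item[(a)] There is a function $\Pi$ such that, for $z\ge0$ and $m:=n-\ell(y)\ge1$,
\[
\iint_{\cA(y,z,\Gamma)^2}\e^{2\eps(J+D_0+D_0')}\,\dd\Q\,\dd\Q\le h(z)^2\,\Pi(y),\qquad\Pi(y)\le Cm^{-2a}.
\]
For a point target, in addition, $\sum_{\ell(y)=n-m}\Pi(y)\le Cm^{-a-3/2}$.
\item[(b)] For $\rho\in\Z$,
\[
\int_{\cA(0,K,\Gamma)}\int_{\cA(\rho e_2,K,\Gamma+\rho e_2)}\big(\e^{2\eps J}-1\big)\,\dd\Q\,\dd\Q\le C\chi(\rho)\,n^{-2a}.
\]
\end{enumerate}
\end{prop}

\section{Proof of Theorem \ref{thm} and Corollary \ref{cor}, assuming Propositions \ref{prop:one} and \ref{prop:two}}\label{sec:main}

In this section constants may also depend on $\P$, $f$ and $u_0$. We use the comparison principle for \eqref{kpp} and the classical hair-trigger effect (see \cite{W82}):
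\begin{itemize}
\item[(HT)] For $b\in(0,1]$, the solution of $\partial_tU=\Delta U+\frac\beta2f(U)$ with $U(0,\cdot)=b\mathbf 1_{\{0\}}$ tends to $1$ at every site.
\end{itemize}
Since $\xi\ge\beta/2$, translates of $U$ are subsolutions of \eqref{kpp}. In particular, by \eqref{mckean}, a BRWRE occupies a given site at bounded distance from its starting point at time $s$ with probability tending to $1$ as $s\to\infty$, uniformly in $\xi$.

By (HT) it suffices to consider $x$ with $t_x$ large. In case (ii) we may assume that $x$ is a multiple of $e_1$. The function $\tilde u(t,y):=u(t,x-y)$ solves \eqref{kpp} in an environment with law $\P$, which we again call $\xi$. We must estimate $\tilde u(t,0)$. In case (i), $\tilde u(0,\cdot)$ is supported within a fixed integer distance $R_0$ of $x$. In case (ii), it is the indicator of $\{\ell\ge\ell(x)\}$.

Let $e=x/|x|$. After a lattice symmetry, $\langle\theta_e,e_1\rangle\ge r_0/\sqrt d$. Since $c_*(e)e=\nabla\Lambda(\theta_e)=\hE Y/\hE\tau$, we then have $\ell(x)\ge c|x|$. In case (ii) no symmetry is needed, because $\theta(v)$ is a multiple of $e_1$ whenever $v$ is, by uniqueness. We use point targets in case (i) and planar targets in case (ii). In both cases,
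\begin{equation}\label{tx}
\Lambda(\theta_e)\,t_x-\langle\theta_e,x\rangle=a\log|x| .
\end{equation}

\subsection{The front is not early}
Take $\theta=\theta_e$ and write $\Lambda=\Lambda(\theta)$. Then $\hE V=-I(c_*(e)e)\hE\tau=0$, so $\kappa=0$ and $H=V$. Put $\hat x:=x-R_0e_1$ in case (i) and $\hat x:=x$ in case (ii). Let $n:=\ell(\hat x)$, let $\Gamma$ be the target containing $\hat x$, and write $\mathsf d(y):=\mathrm{dist}(y,\Gamma)$. The datum $\tilde u(0,\cdot)$ vanishes below level $n$.

Given $t\ge0$, define $z$ by $\Lambda t-\langle\theta,\hat x\rangle=a\log n-z$. By \eqref{tx}, $z=\Lambda\cdot(t_x-t)+O(1)$. We claim that, if $z\ge0$,
\begin{equation}\label{upper}
\E\sup_{t'\le t}\tilde u(t',0)\le C(1+z)^2\e^{-z}.
\end{equation}
By Markov's inequality this gives the first half of the theorem.

We start with a deterministic bound. For $\ell(y)=n$ and $s\ge0$,
\begin{equation}\label{crude}
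\tilde u(s,y)\le C\exp\big(\Lambda s-\langle\theta,\hat x-y\rangle-c\,\mathsf d(y)\big).
\end{equation}
If $\mathsf d(y)=0$, which is always so in case (ii), this follows from $\tilde u\le1$. Otherwise, $f(u)\le u$ and Chernoff's bound give
\[
\tilde u(s,y)\le C\exp\big((\Lambda_0(\theta')+\eps)s-\langle\theta',\hat x-y\rangle\big)
\]
for bounded $\theta'$. Choose $\theta'=\theta-\frac12\langle\theta,e_1\rangle e_1+c(\hat x-y)/|\hat x-y|$. If $c$ and $\eps$ are small in terms of $d$ and $\beta$, then $\Lambda_0(\theta')+\eps\le\Lambda_0(\theta)-\eps\le\Lambda$. Since $\hat x-y$ is orthogonal to $e_1$, \eqref{crude} follows.

Now introduce the barrier
\[
\varphi(y):=-z+\max\big\{0,\ a\log n-(d+1)\log(1+\mathsf d(y))\big\},
\]
which satisfies the hypothesis of Proposition \ref{prop:one}(a). Let $\sigma$ be the first of the times $T_1,\dots,T_n$ at which $H(T_l)<\varphi(X_{T_l})$, with $\sigma=\infty$ if there is none. The process $s\mapsto\e^{\int_0^s\xi(X_r)\dd r}\,\tilde u(t'-s,X_s)$ is a bounded submartingale on $[0,t']$. Stop it at $\sigma\wedge T_n\wedge t'$. Use $\tilde u\le1$ at $\sigma$ and \eqref{crude} at $T_n$. The resulting bound increases with $t'$. Averaging it over $\xi$ and using \eqref{Qdef}, we obtain
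\begin{equation}\label{split}
\E\sup_{t'\le t}\tilde u(t',0)\le\int_{\{\sigma<\infty\}}\e^{H(\sigma)}\,\dd\Q+Cn^a\e^{-z}\int_{\{\sigma=\infty,\,T_n\le t\}}\e^{-c\,\mathsf d(X_{T_n})}\,\dd\Q .
\end{equation}
Paths are stopped at $\sigma$ in the first integral and at $T_n$ in the second.

In the first integral,
\[
\e^{H(\sigma)}\le\e^{-z}+n^a\e^{-z}(1+\mathsf d(X_\sigma))^{-d-1}.
\]
Each path there consists of a head and blocks, and ends at the first junction at which $H<\varphi$. As $\hP$ is a probability measure, these paths have total mass at most that of the heads. So the term $\e^{-z}$ contributes at most $C\e^{-z}$.

Consider the other term. By \eqref{expmom}, paths consisting of a head alone contribute at most $Cn^{a-d-1}\e^{-z}\le C\e^{-z}$. For the remaining paths, suppose that the last block starts at $y$ with $H-\varphi(y)\in[j,j+1]$. To cross the barrier it must have size at least $cj$. By \eqref{expmom}, the integral of $(1+\mathsf d(X_\sigma))^{-d-1}$ over this block is at most
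\begin{equation}\label{last}
C\e^{-cj}(1+\mathsf d(y))^{-d-1}.
\end{equation}

In the second integral of \eqref{split}, let $y=X_{T_n}$. The condition $T_n\le t$ gives $H(T_n)\le a\log n-z+C\mathsf d(y)$, and hence $0\le H(T_n)-\varphi(y)\le C\mathsf d(y)$. So the integrand is also bounded by \eqref{last} when $H(T_n)-\varphi(y)\in[j,j+1]$.

Apply Proposition \ref{prop:one}(a) and sum over integers $j\ge0$. The right side of \eqref{split} is at most
\[
C\e^{-z}+Ch(z)^2\e^{-z}\,n^a\sum_{l=1}^n\ \sum_{\ell(y)=l}l^{-3/2}g(y)(1+\mathsf d(y))^{-d-1}.
\]
By \eqref{gmod}, the levels $l\le n/2$ contribute at most $Cn^{-d-1}$ to the double sum. The levels $l>n/2$ contribute at most $Cn^{-a}$. For a point target this follows from $g\le Cn^{-\alpha}$, and for a planar target from \eqref{gmod} and $\mathsf d(y)=n-l$. This proves \eqref{upper}.

\subsection{The front is not late}
Now let $n:=\ell(x)$ and let $\Gamma$ be the target containing $x$. Take $v:=x/t_x$ and $\theta:=\theta(v)$. We have $|v-c_*(e)e|\le C(\log n)/n$. So for large $n$ the tilt $\theta$ is well defined and belongs to $\Theta$. Lemma \ref{lem:ren} gives $x=n\mu$ and $\kappa n=-t_xI(v)$. Expand $I$ to second order at $c_*(e)e$, which lies in the compact set $\{I=0\}$. By \eqref{tx},
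\[
\kappa n=\Lambda(\theta_e)t_x-\langle\theta_e,x\rangle+O\big((\log n)^2/n\big)=a\log n+O(1).
\]
Since $\frac mn\log n\le\log m+1$ for $1\le m\le n$, we obtain
\begin{equation}\label{kappa}
\e^{\kappa n}\ge cn^a,\qquad\e^{\kappa m}\le Cm^a\quad(1\le m\le n).
\end{equation}
A path from $0$ to $\Gamma$ has $H=\Lambda(\theta)(\tau-t_x)$. Thus every path in $\cA^+(\Gamma)$ has duration at most $t_x+C$.

Run the BRWRE from $0$ and freeze particles when they reach level $n$. Let $N$ be the number of frozen particles whose ancestral path lies in $\cA^+(\Gamma)$.

\begin{lemma}\label{lem:moments}
For large $n$, we have $\mathbf EN\ge c$ and $\mathbf E[N(N-1)]\le C$.
\end{lemma}

\begin{proof}
By the many-to-one formula, Proposition \ref{prop:one}(c) and \eqref{kappa},
\[
\mathbf EN=\int_{\cA^+(\Gamma)}\e^{H+\kappa n}\,\dd\Q\ge c .
\]

For the second moment, decompose a pair of particles at their last common ancestor (the many-to-two formula, see \cite{HR17}). This gives
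\[
E_0^\xi[N(N-1)]\le2(\beta+\eps)\int P(\dd\gamma^0)\iint_{\cA(y,z,\Gamma)^2}P(\dd\gamma)P(\dd\gamma')\,\exp\sum_{x'}(L^0_{x'}+L_{x'}+L'_{x'})\xi(x').
\]
Here the trunk $\gamma^0$ is a general path from $0$ with local times $L^0$ and with $K+H(s)\ge0$ throughout. Its endpoint $y$ has level $l\in[0,n)$, and $z:=K+H(\gamma^0)$.

The trunk visits levels $\ge l$ only during its tail. The branches $\gamma,\gamma'$ visit levels $<l$ only during their heads. Hence
\[
\sum_{x'}\min(L^0_{x'},L_{x'}+L'_{x'})\le D(\text{tail of }\gamma^0)+D_0+D_0'.
\]
Use the sitewise inequality behind \eqref{inter} first to separate the trunk from the branches, and then to separate the branches. The $\P$-expectation of the exponential is at most
\[
A(\gamma^0)A(\gamma)A(\gamma')\,\e^{2\eps D(\text{tail of }\gamma^0)}\,\e^{2\eps(J+D_0+D_0')}.
\]
Let $m:=n-l$. If $z\in[j,j+1]$, then $V(\gamma^0)+V(\gamma)+V(\gamma')\le C-j+\kappa n+\kappa m$. Pass to $\Q$ by \eqref{Qdef}, apply Propositions \ref{prop:one}(b) and \ref{prop:two}(a), and sum $h(j)^3\e^{-j}$ over $j$. With \eqref{kappa}, this yields
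\[
\mathbf E[N(N-1)]\le C\sum_{l=0}^{n-1}n^am^a\sum_{\ell(y)=l}(1+l)^{-3/2}g(y)\Pi(y).
\]
For $l\le n/2$ the inner sum is at most $C(1+l)^{-3/2}n^{-2a}$. For $l>n/2$ it is at most $Cn^{-a}m^{-a-3/2}$. Indeed, for a point target we bound $g$ by $Cn^{-\alpha}$ and sum $\Pi$, and for a planar target we bound $\Pi$ and sum $g$. The total is at most $C\sum_l(1+l)^{-3/2}+C\sum_mm^{-3/2}\le C$.
\end{proof}

Fix $\eta>0$, and let $k$ and $\rho$ be large integers. Start a BRWRE at each site $i\rho e_2$, $1\le i\le k$, independently given $\xi$. Let $N_i$ be the corresponding translate of $N$. For $i\ne i'$, inequality \eqref{inter}, Proposition \ref{prop:two}(b) and \eqref{kappa} give
\[
\mathrm{Cov}(N_i,N_{i'})\le C\e^{2\kappa n}\chi((i-i')\rho)\,n^{-2a}\le C\chi((i-i')\rho).
\]
By Lemma \ref{lem:moments} and Chebyshev's inequality,
\[
\mathbf P\Big(\sum_iN_i=0\Big)\le\frac Ck+C\sup_{|\rho'|\ge\rho}\chi(\rho').
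\]
Choose $k$ and $\rho$, independently of $x$, so that this is at most $\eta/4$. Outside a set of environments of probability $\eta/2$, the quenched probability of $\{\sum_iN_i\ge1\}$ is then at least $1/2$.

Fix such an environment. There are a constant $b>0$ and a set $B$ such that $\tilde u(0,\cdot)\ge b\mathbf 1_B$. Here $B$ is a single site within distance $R_0$ of $x$ in case (i), and $B=\Gamma$ in case (ii). Run the BRWRE from $0$, without freezing. Each of the following events has conditional probability at least $1/2$ given the preceding ones:
\begin{enumerate}
\item at a suitable constant time, all the sites $i\rho e_2$ are occupied, by (HT);
\item within a further time $t_x+C$, some particle reaches one of the sets $\Gamma+i\rho e_2$;
\item the set $B$ is occupied at time $t_x+L'$, for a suitable constant $L'$, by (HT) and the strong Markov property.
\end{enumerate}
So the solution $U$ of \eqref{kpp} with nonlinearity $U(1-U)$ and datum $\mathbf 1_B$ satisfies $U(t_x+L',0)\ge1/8$.

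By Assumption B, $f(u)\ge u-Cu^2$. After decreasing $b$ we have $f(bU)\ge bU(1-U)$, so $bU$ is a subsolution and $\tilde u(t_x+L',0)\ge b/8$. A last application of (HT) gives $\tilde u(t,0)\ge1-\eta$ for all $t\ge t_x+L$, with $L$ independent of $x$. Together with \eqref{upper}, this proves Theorem \ref{thm}.\qed

\subsection{Proof of Corollary \ref{cor}}
Take $f(u)=u(1-u)$. By \eqref{mckean} and reflection, $\mathbf P(\mathcal M_t\ge n)=\E u(t,ne_1)$ in case (ii). Inverting $n\mapsto t_{ne_1}$ gives the claim for $\mathcal M_t$. In case (i) with $u_0=\mathbf 1_{\{0\}}$, $\E u(t,x)$ is the probability that $x$ is occupied at time $t$. By (HT) and the strong Markov property there is a constant $s$ such that
\[
\E u(t,x)\le\mathbf P(\mathcal T_x\le t)\le2\,\E u(t+s,x).
\]
This gives the claim for $\mathcal T_x$.\qed

\section{Intersections under a barrier: proof of Propositions \ref{prop:one} and \ref{prop:two}}\label{sec:tech}

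\subsection{The killed walk of the blocks}
Let $(Y_k,H_k)$ be the total displacement and height of $k$ independent blocks with law $\hP$. Let $p_k$ be its density on $\Z^d\times\R$, and let $M_k:=(Y_k-k\hE Y,H_k)$.

By Lemma \ref{lem:ren}, the characteristic function of $(Y,\tau)$ on $[-\pi,\pi]^d\times\R$ has bounded $L^2$ norm, and its modulus at $\zeta$ is at most $1-c\min(|\zeta|^2,1)$. Third moments are bounded by \eqref{expmom}. So the Fourier inversion proof of the local limit theorem \cite[Section XV.5]{Fe71} applies uniformly in $\theta$ and $\P$. Given $Y$, the height is an affine function of $\tau$ with slope $\Lambda(\theta)\in[c,C]$. We conclude that
\begin{equation}\label{llt}
p_k\le Ck^{-(d+1)/2},\qquad p_k(y,w)\ge c_Lk^{-(d+1)/2}\ \text{ if }|(y-k\hE Y,w)|\le L\sqrt k\text{ and }k\ge k_L .
\end{equation}

For $z,w\ge0$, let $G_k(z;y,w)$ be the density of $(Y_k,z+H_k)$ at $(y,w)$ on the event that $z+H_i\ge0$ for all $i\le k$. We take the version given by integrating products of $p_1$. Put $G:=\sum_{k\ge1}G_k$ and $s_k(z):=\min(1,h(z)/\sqrt k)$.

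\begin{lemma}\label{lem:surv}
Let $z\ge0$ and $\sigma:=\inf\{k:z+H_k<0\}$. For every $q\ge2$ and $k\ge1$,
\begin{equation}\label{surv}
\hE\big[(1+|M_k|/\sqrt k)^q;\ \sigma>k\big]\le C_q\,s_k(z).
\end{equation}
The same bound holds with $-H$ in place of $H$.
\end{lemma}

\begin{proof}
The bound on $\hP(\sigma>k)$ is classical. To make its uniformity clear we recall a proof, using the correlation argument of \cite{DSW18}.

From a height in $[j,j+1)$, the walk is killed within $Ch(j)^2$ steps with probability at least $c$. So its expected number of visits to this interval before $\sigma$ is at most $Ch(j)^2$. By \eqref{expmom}, the expected undershoot at $\sigma$ is at most $C\sum_jh(j)^2\e^{-cj}\le C$. Optional stopping gives $\hE[z+H_k;\sigma>k]\le z+C$. Both $(z+H_k)^+$ and $\mathbf 1\{\sigma>k\}$ increase with the increments of $H$. By Harris' inequality,
\[
z+C\ge\hE[H_k^+]\,\hP(\sigma>k)\ge c\sqrt k\,\hP(\sigma>k).
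\]
The Burkholder--Rosenthal inequality now gives
\[
\hE|M_{k\wedge\sigma}|^q\le C_q\,\hE(k\wedge\sigma)^{q/2}\le C_q\,k^{q/2}s_k(z),
\]
and \eqref{surv} follows.
\end{proof}

\begin{lemma}\label{lem:green}
For $l=\ell(y)\ge1$ and $z,w\ge0$,
\begin{gather}
G(z;y,w)\le Ch(z)h(w)\,l^{-3/2}g(y),\label{G1}\\
\int_0^\infty G(z;y,w)h(w)\,\dd w\le Ch(z)g(y),\qquad\int_0^\infty h(z)G(z;y,w)\,\dd z\le Ch(w)g(y).\label{G2}
\end{gather}
\end{lemma}

\begin{proof}
Let $q:=2d+7$ and $\Delta_k:=(y-k\hE Y,w-z)$. We first show that
\begin{equation}\label{Gk}
G_k(z;y,w)\le Ck^{-(d+1)/2}\,s_k(z)s_k(w)\,(1+|\Delta_k|/\sqrt k)^{-q}.
\end{equation}
For $k\le3$ this follows from the density bound in Lemma \ref{lem:ren}. For $k\ge4$, split the steps into four nearly equal groups. Let $\omega_i:=(1+|M^{(i)}|/\sqrt k)^q$, where $M^{(i)}$ is the centered increment of group $i$. Then
\[
(1+|\Delta_k|/\sqrt k)^q\le C\,\omega_1(\omega_2+\omega_3)\,\omega_4 .
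\]
Keep the killing only in the first group, read forwards from $z$, and in the last group, read backwards from $w$. Integrate these two groups by \eqref{surv}. Of the two middle groups, integrate the one carrying a weight and bound the density of the other by \eqref{llt}. This proves \eqref{Gk}.

Each block raises the level, so only $k\le l$ contribute to $G$. Let $\bar\ell:=\hE\ell(Y)$ and $r:=|y-l\mu|+|w-z|$. Since $\hE Y=\bar\ell\mu$, we have $|\Delta_k|\ge c(|l-k\bar\ell|+r)$. The terms with $k\ge l/(2\bar\ell)$ therefore sum to at most
\[
Cl^{-d/2}s_l(z)s_l(w)(1+r/\sqrt l)^{1-q}.
\]
The other terms sum to at most $Cl(\sqrt l+r/\sqrt l)^{-q}\le Cl^{-d/2-1}(1+r/\sqrt l)^{-d-3}$. As $s_l(z)s_l(w)\ge1/l$, we obtain
\[
G(z;y,w)\le Cg(y)\,l^{-1/2}s_l(z)s_l(w)\,(1+|w-z|/\sqrt l)^{-3}.
\]
This implies \eqref{G1}. It also bounds the first integral in \eqref{G2} by $Cg(y)s_l(z)(h(z)+\sqrt l)\le Cg(y)h(z)$. The second integral is symmetric.
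\end{proof}

The next lemma allows arbitrary pieces to be inserted into the walk. Let $\mathcal G_y$ be the kernel on $[0,\infty)$ given by $G(z;y,w)\,\dd w$ if $\ell(y)\ge1$, by the identity if $y=0$, and by zero otherwise. Let $\mathcal S_b$ be the kernel which sends $z$ to $z+b$, and kills it if $z+b<0$.

\begin{lemma}\label{lem:chain}
Let $k\ge0$, $x_0,\dots,x_k\in\Z^d$, $b_0,\dots,b_{k+1}\in\R$ and $z,w\ge0$. Then
\[
\mathcal S_{b_0}\mathcal G_{x_0}\mathcal S_{b_1}\cdots\mathcal G_{x_k}\mathcal S_{b_{k+1}}\big(z,[w,w+1]\big)\le\frac{C^{k+1}h(z)h(w)}{(1+\sum_i|\ell(x_i)|)^{3/2}}\prod_{i=0}^kg(x_i)\prod_{i=0}^{k+1}(1+|b_i|).
\]
\end{lemma}

\begin{proof}
We may assume that no kernel vanishes and that some $x_i\ne0$. Choose $i$ with $\ell(x_i)$ maximal. (Isolating the longest gap is a standard device for directed polymers; see \cite{Si95}.) Let $\nu$ be the image of $\delta_z$ under the kernels to the left of $\mathcal G_{x_i}$. Let $\psi(w')$ be the mass sent from $w'$ into $[w,w+1]$ by the kernels to its right. By \eqref{G1}, the quantity to be bounded is at most
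\[
C\ell(x_i)^{-3/2}g(x_i)\int h\,\dd\nu\int_0^\infty h(w')\psi(w')\,\dd w'.
\]
To estimate $\int h\,\dd\nu$, start from $h(z)$. By the first bound in \eqref{G2}, each $\mathcal G_{x_j}$ multiplies the integral by at most $Cg(x_j)$. Each $\mathcal S_b$ multiplies it by at most $1+|b|$. To estimate $\int h\psi$, start from $\int_w^{w+1}h\le2h(w)$ and move leftwards. The second bound in \eqref{G2} and the translation invariance of Lebesgue measure give the same factors. Finally, $\ell(x_i)\ge(1+\sum_j\ell(x_j))/(k+2)$.
\end{proof}

We will apply this lemma after fixing the shapes of some pieces, whose heights are the $b_i$. A piece of size $D$ changes positions, levels and heights by at most $CD$. By \eqref{gmod}, ignoring these changes costs at most a factor $C(1+D)^C$ per piece. By \eqref{expmom} this factor has a bounded integral, even when multiplied by $\e^{\delta D}$.

\subsection{Proof of Proposition \ref{prop:one}}\

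\noindent\emph{Part (a).} Let $\sigma':=\inf\{k:z+H_k<-(d+1)\log(1+|Y_k|)\}$. By \eqref{Gk}, for $i\ge1$,
\[
\hP\Big(H_i=\min_{i'\le i}H_{i'},\ \sigma'>i\Big)\le\sum_{y}\int_0^{z+(d+1)\log(1+|y|)}G_i(r;y,0)\,\dd r\le C\,\frac{(h(z)+\log i)^2}{i^{3/2}} .
\]
Decompose at the minimum of $H_0,\dots,H_k$, and apply Lemma \ref{lem:surv} after that time. We get
\[
\hP(\sigma'>k)\le C\sum_{i=0}^k\frac{(h(z)+\log(1+i))^2}{(1+i)^{3/2}(1+k-i)^{1/2}}\le\frac{Ch(z)^2}{\sqrt k}.
\]
The last step of the proof of Lemma \ref{lem:surv} now gives \eqref{surv} for $\sigma'$, with $h(z)^2/\sqrt k$ in place of $s_k(z)$. The same holds for $-H$.

Consider the block walk started at a site $y_0$ with height $\varphi(y_0)+z'$, and killed below $\varphi$. Suppose that it arrives at $y$ with height $\varphi(y)+w$. By the hypothesis on $\varphi$, it satisfies the logarithmic constraint above both forwards from $z'$ and backwards from $w$. So the proof of Lemma \ref{lem:green} bounds its Green density by
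\[
Ch(z')^2h(w)^2\,\ell(y-y_0)^{-3/2}g(y-y_0).
\]
Take $y_0$ to be the endpoint of the head, so that $z'\le z+CD_0$, and integrate over the head. The paths consisting of a head alone have mass at most $C\e^{-c|y|}$, which also satisfies the required bound.

\smallskip\noindent\emph{Part (b).} Paths without a cut time contribute at most $C\e^{-c|y|}$. For the other paths, fix the head and the tail, apply Lemma \ref{lem:chain} with $k=0$, and integrate over these two pieces.

\smallskip\noindent\emph{Part (c).} We first show that, for large $n$,
\begin{equation}\label{Glow}
G(0;y,w)\ge cn^{-(d+2)/2}\qquad\text{if }\ell(y)=n,\ |y-n\mu|\le\sqrt n,\ w\in[0,1].
\end{equation}
Let $k:=\lfloor n/(4\bar\ell)\rfloor$, and let $\sigma$ be as in Lemma \ref{lem:surv} with $z=0$. Optional stopping gives $\hE[H_k;\sigma>k]\ge\hE H_1^-\ge c$. By \eqref{surv}, the events $\{H_k<c_1\sqrt n\}$ and $\{|M_k|>C_1\sqrt n\}$ contribute at most $Cc_1+C/C_1$ to this expectation. For suitable $c_1$ and $C_1$ it follows that
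\[
\hP\big(\sigma>k,\ H_k\ge c_1\sqrt n,\ |M_k|\le C_1\sqrt n\big)\ge c/\sqrt n .
\]
Impose this event on the first $k$ steps. Impose its analogue for $-H$ on the last $k$ steps, read backwards. Between them place $j$ steps, where $|j+2k-n/\bar\ell|\le\sqrt n$. These $j$ steps must join two points of height at least $c_1\sqrt n$, with an increment within $C\sqrt n$ of its mean. We claim that the killed density for doing so is at least $cn^{-(d+1)/2}$. Summing over the choices of $j$, of which there are at least $\sqrt n$, then gives \eqref{Glow}.

To prove the claim, divide the $j$ steps into $R$ nearly equal groups, where $R$ is a large constant. Require the intermediate points to lie in balls of radius $\sqrt{n/R}$, with centers equally spaced on the segment between the two given points. The increment of each group is then within $3\sqrt{n/R}$ of its mean. By \eqref{llt}, its density without killing is at least $c(n/R)^{-(d+1)/2}$, with $c$ independent of $R$.

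If killing occurs in a group, the height moves by at least $c_1\sqrt n/2$ in its first half, read forwards, or in its second half, read backwards. Apply Kolmogorov's inequality to that half and \eqref{llt} to the other. The density lost is at most $CR^{-1}(n/R)^{-(d+1)/2}$. Fix $R$ so that this is at most half the lower bound, and integrate over the balls. This proves the claim.

By \eqref{Glow}, the concatenations of blocks which end in $\Gamma$, have $H\ge0$ at all cut times and have final height in $[0,1]$ have mass at least $cn^{-a}$. Such a path belongs to $\cA^+(\Gamma)$ unless one of its blocks starts at some height $w\ge0$ and has size at least $c(K+w)$. Sum over the starting site $y$ and the height $w$ of this block. Apply \eqref{G1} before and after it, and \eqref{expmom} to the block itself. The exceptional paths have mass at most
\[
C\e^{-cK}\sum_{l=0}^{n-1}(1+l)^{-3/2}(n-l)^{-3/2}\sum_{\ell(y)=l}\ \sum_{x\in\Gamma}g(y)g(x-y)\le C\e^{-cK}n^{-a}.
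\]
Here the inner double sum is at most $Cn^{3/2-a}$ by \eqref{gmod}. For a point target this uses that one of $l$ and $n-l$ is at least $n/2$. Choosing $K$ large completes the proof.\qed

\subsection{Proof of Proposition \ref{prop:two}}
Let $S$ be a finite set of sites and $\gamma$ a path stopped at $T_n$. If the points of $S$ are sites of distinct pieces of $\gamma$, define
\[
W_S(\gamma):=\exp\Big(\delta\sum_BD(B)\Big),
\]
where $B$ runs over the head and the blocks which meet $S$. Otherwise put $W_S(\gamma):=0$. Let $\lambda:=4\eps/\delta\le1$.

\begin{lemma}\label{lem:match}
For any two paths $\gamma,\gamma'$ stopped at $T_n$,
\[
\e^{2\eps J}-1\le\sum_{S\ne\emptyset}\lambda^{|S|}W_S(\gamma)W_S(\gamma'),\qquad\e^{2\eps(J+D_0+D_0')}\le\sum_S\lambda^{|S|}W_S(\gamma)W_S(\gamma').
\]
\end{lemma}

\begin{proof}
Join a piece of $\gamma$ to a piece of $\gamma'$ when they share a site. Let $\mathfrak M$ be a maximal matching in this bipartite graph. A common site belongs to exactly one piece of each path, and by maximality at least one of these two pieces is matched. Hence
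\[
J\le\sum_{(B,B')\in\mathfrak M}\big(D(B)+D(B')\big).
\]
By convexity, $\e^{2\eps s}\le1+\lambda\e^{\delta s/2}$ for $s\ge0$. Therefore
\[
\e^{2\eps J}\le\sum_{\mathfrak M'\subset\mathfrak M}\lambda^{|\mathfrak M'|}\prod_{(B,B')\in\mathfrak M'}\e^{\delta(D(B)+D(B'))/2}.
\]
Choose one common site for each matched pair. Distinct subsets $\mathfrak M'$ then give distinct sets $S$, whose points lie in distinct pieces of both paths. This proves the first bound. The second follows on multiplying by $\e^{2\eps(D_0+D_0')}\le\e^{\delta(D_0+D_0')/2}$.
\end{proof}

\begin{lemma}\label{lem:marks}
Let $m:=n-\ell(y_0)\ge1$ and $z\ge0$. Let $S=\{y_1,\dots,y_k\}$ with $k\ge0$ and $\ell(y_1)<\dots<\ell(y_k)$. Then
\[
\int_{\cA(y_0,z,\Gamma)}W_S\,\dd\Q\le C^{k+1}h(z)\,m^{-3/2}\sum_{y_{k+1}\in\Gamma}\ \prod_{i=0}^kg(y_{i+1}-y_i).
\]
\end{lemma}

\begin{proof}
Fix the endpoint $y_{k+1}$, and keep the barrier only at cut times. First consider the paths whose head does not meet $S$. Fix the head $B_0$. For $1\le i\le k$, fix the shape $B_i$ of the block containing $y_i$, and the site of $B_i$ which is placed at $y_i$. There are at most $D_i:=D(B_i)$ choices for this site.

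The rest of the path consists of $k+1$ possibly empty strings of blocks. Their displacements $x_0,\dots,x_k$ are now determined. With $D_{k+1}:=0$, they satisfy
\[
|x_i-(y_{i+1}-y_i)|\le D_i+D_{i+1},\qquad m\le\Big(1+\sum_i|\ell(x_i)|\Big)\prod_i(1+D_i).
\]
Apply Lemma \ref{lem:chain} with $b_i=H(B_i)$, $b_{k+1}=0$ and $w=K$, and then use \eqref{gmod}. The strings have mass at most
\[
C^{k+1}h(z)\,m^{-3/2}\prod_{i=0}^kg(y_{i+1}-y_i)\,(1+D_i)^C .
\]
Multiply by $\prod_i(1+D_i)\e^{\delta D_i}$ and integrate over $B_0,\dots,B_k$ by \eqref{expmom}.

If the head meets $S$, it does so at $y_1$ only, and $|y_1-y_0|\le D_0$. Repeat the argument with $S\setminus\{y_1\}$. Before integrating over the head, insert the bound
\[
g(y_2-y_0)\le C(1+D_0)^{4d}g(y_1-y_0)g(y_2-y_1),
\]
which follows from \eqref{gmod} and $g(0)=1$.
\end{proof}

\noindent\textbf{Completing the proof of Proposition \ref{prop:two}.}
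Let $m=n-\ell(y)\ge1$ and define
\[
\Sigma_k(y,z,\rho):=\sum_{|S|=k}\ \int_{\cA(y,z,\Gamma)}W_S\,\dd\Q\ \int_{\cA(y+\rho e_2,z,\Gamma+\rho e_2)}W_S\,\dd\Q .
\]
Only sets $S$ whose points have distinct levels contribute, so Lemma \ref{lem:marks} applies to both integrals. Put $g_\pm(x):=g(x)g(x\pm\rho e_2)$. Then $\|g_\pm\|_1\le\chi(\rho)\le C$, and $\|g^2\|_1\le C$ by \eqref{gsum}.

For a planar target, sum over the two endpoints by \eqref{gmod}, and then over $y_k,\dots,y_1$. This gives
\begin{equation}\label{Sigma}
\Sigma_0\le Ch(z)^2m^{-2a},\qquad\Sigma_k\le C^{k+1}\chi(\rho)\,h(z)^2m^{-2a}\quad(k\ge1).
\end{equation}

For a point target $\{x\}$, Lemma \ref{lem:marks} gives $\Sigma_0\le Ch(z)^2m^{-3}g(x-y)^2$ and
\begin{equation}\label{conv}
\Sigma_k\le C^{k+1}h(z)^2m^{-3}\,\big(g_-*(g^2)^{*(k-1)}*g_+\big)(x-y)\qquad(k\ge1).
\end{equation}
In each term of the convolution, one of the $k+1$ increments has level at least $m/(k+1)$. Bound its factor by $((k+1)/m)^{2\alpha}$, and sum over the other increments freely. At least one of $g_-$ and $g_+$ is among the factors summed. Since $3+2\alpha=2a$, we again obtain \eqref{Sigma}.

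Still for a point target, take $\rho=0$ and sum the right side of \eqref{conv} over all $y$ of level $n-m$. Once the other increments are fixed, the long increment ranges over a single level. By \eqref{gsum} it contributes at most $C((k+1)/m)^{\alpha}$. So the sum is at most
\begin{equation}\label{levelsum}
C^{k+1}h(z)^2m^{-3-\alpha}=C^{k+1}h(z)^2m^{-a-3/2}.
\end{equation}
The same holds for the bound on $\Sigma_0$.

The constant $C$ in \eqref{Sigma}--\eqref{levelsum} depends only on $d$ and $\beta$. Choose $\eps$ so small that $C\lambda\le1/2$. Multiply these bounds by $\lambda^k$ and sum over $k$. By Lemma \ref{lem:match}, the sum over $k\ge0$ with $\rho=0$ gives part (a), where $\Pi(y)$ is the resulting bound divided by $h(z)^2$. The sum over $k\ge1$ with $y=0$ and $z=K$ gives part (b).\qed

\end{document}
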